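\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{observation}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{1-Factorizations in Random Subgraphs of Regular Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a $k$-regular bipartite graph on $2n$ vertices. Take $k$ independent random subgraphs of $G$, each keeping every edge with probability $p$. When can one choose a perfect matching from each so that the matchings partition $G$? For $G=K_{n,n}$ this is the threshold problem for Latin squares. We prove that $p=O(\rho\log n)$ suffices for every $G$, where $\rho$ is the largest effective resistance of an edge, and that this bound is best possible. In particular, the threshold is $\Theta(\log n/k)$ for all edge-transitive graphs and for all graphs with second eigenvalue at most $k-\Omega(1)$. For an arbitrary $G$, $p=O(\log n/k)$ suffices once a fixed set of $O(n\log n)$ edges is added to each subgraph.

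The proof rests on two new results. Both the partitions in the Kadison--Singer problem and the signings in the Koml\'os problem can be sampled so that any pattern on $s$ coordinates is at most $(1+\eps)^s$ times as likely as under independent choices.
\end{abstract}

\maketitle

\section{Introduction}

For a graph $G$, write $G(p)$ for the random subgraph that keeps each edge independently with probability $p$. Erd\H{o}s and R\'enyi \cite{ER} showed that $K_{n,n}(p)$ acquires a perfect matching at $p\sim\log n/n$. It is natural to ask how much of this survives when $K_{n,n}$ is replaced by an arbitrary $k$-regular bipartite graph $G$ on $2n$ vertices. Goel, Kapralov and Khanna \cite{GKK} proved that $p=O(n\log n/k^2)$ always suffices. Glebov, Luria and Simkin \cite{GLS} proved that isolated vertices are the only obstruction when $k=\omega(n/\log^{1/3}n)$, and that this fails for slightly sparser graphs.

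By K\"onig's theorem, $G$ has much more than one perfect matching: it has a \textbf{1-factorization}, a partition of its edges into $k$ perfect matchings. We study the robustness of this stronger fact. Let $G_1,\dots,G_k$ be independent copies of $G(p)$. We say that they \textbf{factorize} $G$ if there are perfect matchings $M_i\subseteq G_i$ that partition $E(G)$. Equivalently, each edge receives a $p$-random list of colors from $[k]$, and $G$ can be properly edge-colored from these lists. No color is spare, so every color must be used at every vertex.

For $G=K_{n,n}$ this is the threshold problem for Latin squares. It was raised by Johansson, and the answer $\Theta(\log n/n)$ was conjectured by Casselgren and H\"aggkvist \cite{CH} and by Luria and Simkin \cite{LS}. Sah, Sawhney and Simkin \cite{SSS} obtained $n^{-1+o(1)}$, and Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO} obtained $O(\log^2n/n)$. The conjecture was then proved by Keevash \cite{K} and by Jain and Pham \cite{JP}. Keevash's theorem also covers quasirandom graphs of linear degree, and sparser quasirandom graphs that are themselves drawn from a suitable distribution. These proofs all use that the edges of $G$ are evenly distributed.

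Our main result applies to every regular bipartite graph. Call a random map $\phi$ on a set $E$ \textbf{$q$-spread} if $\Prob[\phi|_S=\sigma]\le q^{|S|}$ for every $S\subseteq E$ and every map $\sigma$ on $S$. We regard a 1-factorization as a map $E(G)\to[k]$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a $k$-regular bipartite graph on $2n$ vertices in which every edge has effective resistance at most $\rho$. Then $G$ has a $C\rho$-spread random 1-factorization. Consequently, if $p\ge C\rho\log n$, then a.a.s.\footnote{That is, with probability tending to $1$ as $n\to\infty$. Values of $p$ above $1$ are read as $1$.} $G_1,\dots,G_k$ factorize $G$.
\end{thm}

In any $k$-regular graph the average resistance of an edge is less than $2/k$. So $p=O(\log n/k)$ suffices whenever no edge is far above average. This is a weak requirement.

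\begin{cor}\label{cor:main}
Fix $\eps>0$, and let $G$ be a $k$-regular bipartite graph on $2n$ vertices with $k\ge\log n$. The threshold for $G_1,\dots,G_k$ to factorize $G$ is $\Theta_\eps(\log n/k)$ in each of the following cases.
\begin{enumerate}
\item The second largest adjacency eigenvalue of $G$ is at most $k-\eps$.
\item $G$ is edge-transitive.
\item $k\ge\eps n$ and $G$ is $\eps k$-edge-connected.
\end{enumerate}
\end{cor}

The spectral gap in (a) is an additive constant, however large $k$ is. Even with no hypothesis on $G$, only a few edges can be responsible for a larger threshold.

\begin{thm}\label{thm:all}
There is an absolute constant $C$ such that every $k$-regular bipartite graph $G$ on $2n$ vertices has a set $F$ of at most $Cn\log n$ edges with the following property. If $p\ge C\log n/k$, then a.a.s.\ $G_1\cup F,\dots,G_k\cup F$ factorize $G$.
\end{thm}

Thus every regular bipartite graph can be factorized from $k$ independent, identically distributed samples with $O(n\log n)$ edges each. Non-uniform sampling was used to find a single perfect matching in \cite{GKK2}.

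Some connectivity hypothesis is needed in Corollary \ref{cor:main}, even for dense graphs, and the bound in Theorem \ref{thm:main} has the right order.

\begin{prop}\label{prop:limits}\leavevmode
\begin{enumerate}
\item Let $G$ be a $k$-regular bipartite graph on $2n$ vertices with edge-connectivity $\kappa\ge1$. If $p=o(1/\sqrt{k\kappa})$, then a.a.s.\ $G_1,\dots,G_k$ do not factorize $G$. If $p\ge C\log^2n/\kappa$, then a.a.s.\ they do.
\item For $\log k\le r\le k/2$ there is a $k$-regular bipartite graph $G$ with $n=k^2$ and all edge resistances $O(1/r)$, such that for $p\le\log n/(20r)$, a.a.s.\ $G_1,\dots,G_k$ do not factorize $G$.
\end{enumerate}
\end{prop}

By (a), a connected $G$ has threshold at most $(\log n)^{O(1)}/k$ if and only if its edge-connectivity is at least $k/(\log n)^{O(1)}$. We do not know whether $\log^2n$ can be replaced by $\log n$ there. We do not obtain sharp constants or hitting times.

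As in \cite{KKKMO,K,JP}, we find a spread partition of $G$ into regular graphs of small degree, and as in \cite{JP} we do so by repeated splitting. The difficulty is that the pieces must stay exactly regular down to constant degree. This requires control of all their cuts, at a density where union bounds fail and where $G$ need not expand. We get this control from spread versions of the Kadison--Singer theorem of Marcus, Spielman and Srivastava \cite{MSS} (Theorem \ref{thm:KS}) and of the Koml\'os bound recently proved by Guo, Fang and Lu \cite{GFL} (Theorem \ref{thm:komlos}). The argument works for all totally unimodular systems (Theorem \ref{thm:TU}).

Section \ref{sec:structure} finds the set $F$ and bounds the resistances in Corollary \ref{cor:main}. Section \ref{sec:random} proves the two sampling theorems. Section \ref{sec:proof} proves Theorems \ref{thm:main} and \ref{thm:all} and Corollary \ref{cor:main}. Proposition \ref{prop:limits} is proved in Appendix \ref{app}.

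\subsection{Notation}

Graphs are simple, $n\ge2$, logarithms are natural, and implicit constants are absolute unless indicated. We write $\preceq$ for the positive semidefinite order and $Q^+$ for the pseudoinverse of $Q$.

For a family of vectors $(b_e)_{e\in E}$ and a set $A\subseteq E$, put
\[
b(A)=\sum_{e\in A}b_e,\qquad Q(A)=\sum_{e\in A}b_eb_e^T,\qquad Z(A)=\Big\{\sum_{e\in A}t_eb_e:|t_e|\le1\Big\}.
\]
The \textbf{leverage} of $e\in A$ in $A$ is $b_e^TQ(A)^+b_e$.

If $G$ has parts $X,Y$, we take $b_{xy}=\one_x-\one_y$ for $x\in X$ and $y\in Y$. These vectors are the columns of a totally unimodular matrix, and $A$ is a perfect matching exactly when $b(A)=\one_X-\one_Y$. For a subgraph $H$, the matrix $L_H=Q(E(H))$ is its Laplacian, and the leverage of an edge $e=uv$ of $H$ is its \textbf{effective resistance} $R_H(e)$. This equals the least squared Euclidean norm of a unit flow from $u$ to $v$. Its reciprocal is the minimum of $f^TL_Hf$ over all $f:V(H)\to[0,1]$ with $f(u)=1$ and $f(v)=0$.

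We pass from spread to thresholds by the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}. The following form follows from Bell's refinement \cite{Bell} of the Park--Pham theorem \cite{PP}.

\begin{thm}\label{thm:FKNP}
There is an absolute constant $K$ with the following property. Let $\ell\ge2$, and let $A$ be a random subset of a finite set $\Omega$ with $|A|\le\ell$ and $\Prob[S\subseteq A]\le q^{|S|}$ for all $S\subseteq\Omega$. If $p\ge Kq\log\ell$, then with probability at least $1-1/\ell$ a $p$-random subset of $\Omega$ contains a possible value of $A$.
\end{thm}

\section{A Structural Lemma}\label{sec:structure}

In this section $G$ is a $k$-regular bipartite graph on $2n$ vertices. Deleting an edge of high resistance can raise the resistance of others. The following lemma shows that this process stops early.

\begin{lem}\label{lem:core}
There is a subgraph $H\subseteq G$ with $|E(G)\setminus E(H)|=O(n\log n)$ and $R_H(e)\le42/k$ for all $e\in E(H)$.
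\end{lem}

Put $\mu=(2n)^{-2}$. For $H\subseteq G$, let $M_H=L_H+\mu I$, indexed by $V(H)$, and let $D_H$ be its diagonal part. We write $M_H[W]$ for a principal submatrix.

\begin{claim}\label{clm:det}
If every vertex of $W\subseteq V(H)$ has degree at least $k/5$ in $H$, then
\[
\log\det M_H[W]\ge\log\det D_H[W]-O(|W|\log n/k).
\]
\end{claim}

\begin{proof}
Write $D_H[W]^{-1/2}M_H[W]D_H[W]^{-1/2}=I-P$. Then $\tr P=0$, and since $H$ is simple, $\tr P^2\le5|W|/k$. Every eigenvalue $z$ of $P$ is at most $1-\mu/(k+\mu)$, so $\log(1-z)\ge-z-O(\log n)z^2$. Now sum over the eigenvalues.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
We may assume $k\ge20$, since otherwise the empty graph will do. Start with $H=G$. While some edge $e$ has $R_H(e)>42/k$, perform a \emph{round}: delete $e$, and then repeatedly delete vertices of degree less than $k/4$.

Suppose there are $s$ rounds, in which $r$ vertices are deleted in total. Each of these vertices takes fewer than $k/4$ edges with it, having already lost more than $3k/4$. Hence $3kr/4\le2s+kr/4$, that is, $kr/4\le s$. So at most $2s$ edges are deleted altogether.

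To bound $s$, let $\Phi(H)=\log\det M_H-\log\det D_H$. Consider a round that deletes the edge $e$, the vertex set $W$, and $f$ edges in all, leaving $H'$. All nonzero Laplacian eigenvalues of a graph on at most $2n$ vertices are at least $\mu$. Thus $b_e^TM_H^{-1}b_e\ge R_H(e)/2$, and
\[
\log\det M_{H-e}=\log\det M_H+\log(1-b_e^TM_H^{-1}b_e)\le\log\det M_H-21/k.
\]
Since $M_{H-e}\succeq0\oplus M_{H'}$, the Schur complement of $M_{H-e}[W]$ in $M_{H-e}$ is at least $M_{H'}$. By Claim \ref{clm:det},
\[
\log\det M_{H'}\le\log\det M_{H-e}-\log\det D_{H-e}[W]+O(|W|\log n/k).
\]
All degrees in $H-e$ and in $H'$ are at least $k/5$, so
\[
\log\det D_H-\log\det D_{H-e}[W]-\log\det D_{H'}\le10f/k.
\]
Together these give $\Phi(H')-\Phi(H)\le(10f-21)/k+O(|W|\log n/k)$. Over all rounds, $\Phi$ therefore changes by at most $-s/k+O(n\log n/k)$. Initially $\Phi\le0$ by Hadamard's inequality, and finally $\Phi\ge-O(n\log n/k)$ by Claim \ref{clm:det}. Hence $s=O(n\log n)$.
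\end{proof}

In the cases of Corollary \ref{cor:main} no edges need to be deleted.

\begin{lem}\label{lem:resist}
Let $e$ be an edge of $G$.
\begin{enumerate}
\item If the second eigenvalue of $G$ is at most $k-\eps$, then $R_G(e)\le(2+\sqrt{2/\eps})^2/k$.
\item If $G$ is edge-transitive, then $R_G(e)\le2/k$.
\item If $G$ is $\kappa$-edge-connected, then $R_G(e)=O(n/(k\kappa))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e=uv$. For (a), send $1/k$ from $u$ to each of its neighbors, and $1/k$ to $v$ from each of its neighbors. This flow has norm at most $2/\sqrt k$. The remaining demand has sum zero and norm $\sqrt{2/k}$, so it is met by a flow of norm at most $\sqrt{2/(\eps k)}$.

For (b), all $nk$ resistances are equal, and their sum is the rank of $L_G$.

For (c), write $\mathcal E(f)=f^TL_Gf$, and let $f:V(G)\to[0,1]$ satisfy $f(u)=1$ and $f(v)=0$. Divide $[0,1]$ into $L=\lceil8n/k\rceil$ equal intervals. For each interval, truncate $f$ to it and rescale, obtaining a function $g$ with values in $[0,1]$. These functions satisfy $\sum_g\mathcal E(g)\le L^2\mathcal E(f)$.

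At least half of them take fractional values on at most $k/2$ vertices. For such a $g$, let $U=\{g\ge1/2\}$ and $h=g-\one_U$. Every vertex has at least $k/2$ neighbors on which $g$ is integral, so $\mathcal E(g)\ge k\|h\|_2^2/2$. Hence $\mathcal E(h)\le2k\|h\|_2^2\le4\mathcal E(g)$, and $\kappa\le\mathcal E(\one_U)\le9\mathcal E(g)$. It follows that $\mathcal E(f)\ge\kappa/(18L)$.
\end{proof}

\section{Properties of Random Partitions and Signings}\label{sec:random}

\subsection{A spread Kadison--Singer theorem}

Marcus, Spielman and Srivastava \cite{MSS} showed that a sum of small independent rank-one matrices has nearly optimal norm with positive probability. We show that the good outcomes support a distribution that is almost as spread as the original one. The analogous property of the Lov\'asz local lemma, due to Haeupler, Saha and Srinivasan \cite{HSS}, is the tool used in \cite{JP}.

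\begin{thm}\label{thm:KS}
Let $0<\eps\le1/2$. For $i\in[m]$, let $P_i$ be a probability measure on a finite set $\Omega_i$, let $v_i:\Omega_i\to\R^d$, and let $\bar A_i=\sum_cP_i(c)v_i(c)v_i(c)^T$. Suppose that $\sum_i\bar A_i\preceq I$ and $\tr\bar A_i\le\eps^3$ for all $i$. Then there is a random $\omega\in\prod_i\Omega_i$ that always satisfies $\sum_iv_i(\omega_i)v_i(\omega_i)^T\preceq(1+4\eps)I$, and such that for all $S\subseteq[m]$ and all $\sigma$,
\[
\Prob[\omega|_S=\sigma]\le(1-\eps)^{-|S|}\prod_{i\in S}P_i(\sigma_i).
\]
\end{thm}

For a tuple $\bA=(A_1,\dots,A_m)$ of positive semidefinite matrices, the mixed characteristic polynomial is
\[
\chi[\bA](x)=\prod_i(1-\partial_{w_i})\det\Big(xI+\sum_iw_iA_i\Big)\Big|_{w=0}.
\]
It is monic, it is affine in each $A_i$, and its roots sum to $\sum_i\tr A_i$. A polynomial is \textbf{stable} if it does not vanish when all its variables lie in the open upper half-plane. We use the following facts from \cite[Sections 3--5]{MSS}.
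\begin{itemize}
\item The determinant above is stable. Setting a variable of a stable polynomial to a real number gives a stable polynomial or zero.
\item The polynomial $\chi[\bA]$ is real-rooted. If every $A_i$ has rank at most one, it is the characteristic polynomial of $\sum_iA_i$.
\item If $\sum_iA_i=sI$ and $\tr A_i\le\delta$ for all $i$, then its roots are at most $(\sqrt s+\sqrt\delta)^2$.
\end{itemize}

Put $u=1+4\eps$ and $\Lambda(\bA)=\chi[\bA](u)$. Call $\bA$ \textbf{good} if all roots of $\chi[\bA]$ are less than $u$. Let $\bA^S$ be the tuple obtained by replacing the entries indexed by $S$ with zero.

\begin{claim}\label{clm:good}\leavevmode
\begin{enumerate}
\item Replacing an entry with zero does not increase the largest root. If $\bA$ is good, then $\bA^S$ is good and $0<\Lambda(\bA)\le\Lambda(\bA^S)$.
\item If $\bA^{\{i\}}$ is good and $\Lambda(\bA)>0$, then $\bA$ is good.
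\item If $\bA^{\{i\}}$ is good and $i\notin S$, then $\Lambda(\bA^S)/\Lambda(\bA^{S\cup\{i\}})\ge\Lambda(\bA)/\Lambda(\bA^{\{i\}})$.
\end{enumerate}
\end{claim}

\begin{proof}
Replace a nonzero entry $A_i$ by $tA_i$, where $t\ge0$, and let $\chi_t$ be the resulting polynomial. Its largest root $r(t)$ is continuous and tends to infinity. Suppose that $r(t_1)>x>r(t_2)$ with $t_1<t_2$. Then the affine function $t\mapsto\chi_t(x)$ vanishes on both sides of $t_2$ but not at $t_2$, which is impossible. So $r$ is nondecreasing.

If $\bA$ is good, then $t\mapsto\chi_t(u)$ is positive on $[0,1]$ and vanishes at some $t>1$, so it is decreasing. This proves (a). In (b), $\chi_t(u)>0$ on $[0,1]$ and $r(0)<u$, so $r(1)<u$ by continuity.

For (c), note that if $f$ is stable then $\operatorname{Im}(\partial_wf/f)\le0$ on the product of upper half-planes. Hence $f+z\partial_wf=zf\cdot(1/z+\partial_wf/f)$ is stable, where $z$ is a new variable. It follows that
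\[
\prod_l(1+z_l\partial_{w_l})\det\Big(uI+\sum_lw_lA_l\Big)\Big|_{w=0}
\]
is stable or zero. Fix $j\ne i$ and set $z_l=-1$ for $l\ne i,j$. We get a real polynomial $\alpha+\beta z_i+\gamma z_j+\delta z_iz_j$ that is stable or zero. Then $\beta\gamma\ge\alpha\delta$, since otherwise $z\mapsto-(\alpha+\beta z)/(\gamma+\delta z)$ would preserve the upper half-plane; this is the Rayleigh inequality of \cite{Br}. Evaluating on $\{0,-1\}^2$ gives
\[
\Lambda(\bA^{\{i\}})\Lambda(\bA^{\{j\}})-\Lambda(\bA)\Lambda(\bA^{\{i,j\}})=\beta\gamma-\alpha\delta\ge0.
\]
This is (c) for $S=\{j\}$. The general case follows by adding the elements of $S$ one at a time, since all denominators are positive by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KS}]
Let $\bar\bA=(\bar A_1,\dots,\bar A_m)$. By appending matrices of small trace and using Claim \ref{clm:good}(a), the root bound of \cite{MSS} also holds when $\sum_iA_i\preceq sI$. If one entry of $\bar\bA$ is multiplied by $1/\eps$, the roots are therefore at most $(\sqrt{1+\eps^2}+\eps)^2<u$. Since $\Lambda$ is affine in that entry, $\Lambda(\bar\bA)\ge(1-\eps)\Lambda(\bar\bA^{\{i\}})$ for each $i$. The tuple $\bar\bA$ is itself good, and Claim \ref{clm:good}(c) gives
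\begin{equation}\label{eq:ratio}
\Lambda(\bar\bA^S)/\Lambda(\bar\bA)\le(1-\eps)^{-|S|}.
\end{equation}

We choose $\omega_1,\dots,\omega_m$ in turn, maintaining a good tuple $\bA$ that starts as $\bar\bA$. At step $i$, let $\bA_c$ be $\bA$ with its $i$th entry replaced by $v_i(c)v_i(c)^T$, and let $\Lambda_c=\Lambda(\bA_c)$. Put
\[
\Sigma=\sum_cP_i(c)\max(\Lambda_c,0)\ge\sum_cP_i(c)\Lambda_c=\Lambda(\bA)>0.
\]
Choose $\omega_i=c$ with probability $P_i(c)\max(\Lambda_c,0)/\Sigma$, and replace $\bA$ by $\bA_c$. The new tuple is good by Claim \ref{clm:good}(b). At the end all entries have rank at most one, which gives the matrix inequality.

Fix $S$ and $\sigma$, and let $S_i=S\cap\{i,\dots,m\}$. With $\bA$ denoting the tuple before step $i$, define
\[
M_i=\one[\omega_j=\sigma_j\text{ for all }j\in S\setminus S_i]\cdot\frac{\Lambda(\bA^{S_i})}{\Lambda(\bA)}\prod_{j\in S_i}P_j(\sigma_j).
\]
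Then $M_{m+1}$ is the indicator of $\omega|_S=\sigma$. By \eqref{eq:ratio}, it suffices to show that $(M_i)$ is a supermartingale.

Suppose $i\in S$. Only $c=\sigma_i$ contributes, and only if $\Lambda_c>0$. It is chosen with probability at most $P_i(c)\Lambda_c/\Lambda(\bA)$. By Claim \ref{clm:good}(a), the new ratio $\Lambda(\bA_c^{S_{i+1}})/\Lambda_c$ is at most $\Lambda(\bA^{S_i})/\Lambda_c$. Multiplying these two bounds gives what we need.

Suppose $i\notin S$. Put $W_c=\Lambda(\bA_c^{S_i})$ and $\tau=\Lambda(\bA^{S_i\cup\{i\}})/\Lambda(\bA^{\{i\}})$. By Claim \ref{clm:good}(c), $W_c\ge\tau\Lambda_c$ for every $c$. The expected new ratio is therefore
\[
\tau+\frac1\Sigma\sum_{c:\Lambda_c>0}P_i(c)(W_c-\tau\Lambda_c)
\le\tau+\frac1{\Lambda(\bA)}\sum_cP_i(c)(W_c-\tau\Lambda_c)=\frac{\Lambda(\bA^{S_i})}{\Lambda(\bA)}.\qedhere
\]
\end{proof}

Repeated halving, as in \cite{HO}, gives the form that we use.

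\begin{cor}\label{cor:partition}
There is an absolute constant $c_0>0$ with the following property. Suppose that all leverages in $(b_e)_{e\in A}$ are at most $\rho$, and let $M\le c_0/\rho$ be a power of two. Then there is a $(2/M)$-spread random map $A\to[M]$ each of whose classes $P$ always satisfies
\[
\frac1{2M}Q(A)\preceq Q(P)\preceq\frac2MQ(A).
\]
\end{cor}

\begin{proof}
Suppose that a class $P$ obtained after $j$ halvings satisfies $Q(P)\succeq2^{-j-1}Q(A)$. For $e\in P$ put $u_e=(Q(P)^+)^{1/2}b_e$, so that $\|u_e\|_2^2\le2^{j+1}\rho$. Apply Theorem \ref{thm:KS} with $\eps_j=(2^{j+2}\rho)^{1/3}$, letting $e$ choose uniformly between $\sqrt2(u_e,0)$ and $\sqrt2(0,u_e)$. The resulting split is $1/(2-2\eps_j)$-spread. Each half has form at most $(1/2+2\eps_j)Q(P)$, and hence also at least $(1/2-2\eps_j)Q(P)$. Split different classes independently. Since $\sum_{j<\log_2M}\eps_j=O(c_0^{1/3})$, for small $c_0$ all accumulated error factors lie in $[1/2,2]$.
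\end{proof}

\subsection{A spread Koml\'os theorem}

Guo, Fang and Lu \cite[Theorem 1.1]{GFL} proved that any finite family of vectors with $\|a_e\|_2\le1$ has signs $\xi_e=\pm1$ with $\|\sum_e\xi_ea_e\|_\infty\le3\sqrt{2\pi}$. An elementary proof with another constant is in \cite{KL}. By the dyadic rounding of Lov\'asz, Spencer and Vesztergombi \cite{LSV}, it follows that
\begin{equation}\label{eq:lindisc}
\text{for every }x\in[0,1]^E\text{ there is }y\in\{0,1\}^E\text{ with }\Big\|\sum_e(y_e-x_e)a_e\Big\|_\infty=O(1).
\end{equation}
Ercan \cite{Er} constructs distributions on such signings with entropy bounds and Gaussian comparison inequalities. We need a bound on the probability of every pattern, with a loss per coordinate that tends to zero.

\begin{thm}\label{thm:komlos}
Let $0<\eps\le1$, let $(a_e)_{e\in E}$ be vectors with $\|a_e\|_2\le1$, and let $p\in[0,1]^E$. Write $p_e(1)=p_e$ and $p_e(0)=1-p_e$. There is a random $y\in\{0,1\}^E$ that always satisfies $\|\sum_e(y_e-p_e)a_e\|_\infty=O(\eps^{-3})$, and such that for all $S\subseteq E$ and all $\sigma$,
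\[
\Prob[y|_S=\sigma]\le\exp(\eps|S|)\prod_{e\in S}\big(p_e(\sigma_e)+\eps\big).
\]
\end{thm}

We first prove a continuous version. Cosine weights and Fisher information appear in a related role in \cite{GFL}, which credits them to Smirnov and Vershynin. We use Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pr}.

\begin{lem}\label{lem:cont}
Let $L\ge8$ and $\|a_e\|_2\le1$. There is a random $U\in[-1,1]^E$ with $\|\sum_eU_ea_e\|_\infty\le L$ such that, for each $S\subseteq E$, the density of $U|_S$ with respect to the uniform distribution is at most $\exp(8|S|/L)$.
\end{lem}

\begin{proof}
Let $\psi(z)=\cos^4(\pi z/2L)$ for $|z|\le L$, and $\psi(z)=0$ otherwise. This function is even, log-concave and $C^2$. On $(-L,L)$ the function $h=-(\log\psi)''=(\pi/L)^2\sec^2(\pi z/2L)$ increases with $|z|$, and
\[
\int h\psi\Big/\int\psi=\frac{4\pi^2}{3L^2}\le\frac{16}{L^2}.
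\]
For a vector $z$ put $\Psi(z)=\prod_j\psi(z_j)$. Let $V$ be uniform on $[-1,1]^E$, and let $W_A=\sum_{e\in A}V_ea_e$. We claim that for $e\notin A$,
\begin{equation}\label{eq:onestep}
\E\Psi(W_{A\cup\{e\}})\ge\exp(-8/L)\,\E\Psi(W_A).
\end{equation}

Assume $a=a_e\ne0$. The function $g(t)=\E\Psi(W_A+ta)$ is even, log-concave and compactly supported, with $g(0)>0$. Let $\nu$ be the probability measure on pairs $(V,t)\in[-1,1]^E\times\R$ with density proportional to $\Psi(z)$, where $z=W_A+ta$. Put $s=\partial_t\log\Psi(z)$. Since $\int\partial_t^2\Psi(z)\,dt=0$,
\[
\E_\nu s^2=\sum_ja_j^2\,\E_\nu h(z_j).
\]
If $a_j\ne0$, change variables from $t$ to $z_j$. By Pr\'ekopa's theorem, the density of $z_j$ under $\nu$ is $\psi$ times an even log-concave function. That function is nonincreasing in $|z_j|$, so $\E_\nu h(z_j)\le\int h\psi/\int\psi$. Hence $\E_\nu|s|\le4/L$, and
\[
2g(0)=\int|g'|\le\frac4L\int g.
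\]
Write $g(1)=\exp(-\lambda)g(0)$. By log-concavity, $\int g\le2g(0)(1+1/\lambda)$. Thus $1+1/\lambda\ge L/4$, and $\lambda\le8/L$. The left side of \eqref{eq:onestep} is at least $g(1)$, which proves the claim.

Let $U$ have density proportional to $\Psi(\sum_eU_ea_e)$ on the cube. The density of $U|_S$ is even and log-concave, so it is largest at the origin. There it equals $\E\Psi(W_{E\setminus S})/\E\Psi(W_E)$, which is at most $\exp(8|S|/L)$ by \eqref{eq:onestep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:komlos}]
Put $d(x)=\min(x,1-x)$, and for $t\ge0$ let
\[
r_t=10^4\eps^{-2}(0.95)^t,\qquad L_t=16(t+1)^2/\eps.
\]
We define $x^t\in[0,1]^E$, starting from $x^0=p$. A coordinate $e$ is \emph{frozen} from the first time $t$ at which $d(x^t_e)>r_t$, and then it no longer moves. Each other coordinate moves by
\[
x^{t+1}_e=x^t_e+d(x^t_e)U^t_e.
\]
Here, given the past, $U^t$ comes from Lemma \ref{lem:cont} with parameter $L_t$, applied to the vectors $d(x_e^t)a_e/r_t$ for unfrozen $e$ and to zero vectors for frozen $e$. The sequence converges to a point $x^\infty$ with
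\[
\Big\|\sum_e(x_e^\infty-p_e)a_e\Big\|_\infty\le\sum_tr_tL_t=O(\eps^{-3}).
\]
Coordinates that never freeze converge to $0$ or $1$. We obtain $y$ by rounding the frozen coordinates using \eqref{eq:lindisc}.

If $y_e=\sigma_e$, then either $x_e^\infty=\sigma_e$ or $e$ freezes. Call the union of these two events $B_e$. It depends only on $(U_e^t)_{t\ge0}$. Since $\sum_t8/L_t\le\eps$, the law of $(U^t|_S)_{t\ge0}$ is at most $\exp(\eps|S|)$ times the law of independent uniform variables. So it suffices to show that $\Prob[B_e]\le p_e(\sigma_e)+\eps$ when the $U_e^t$ are independent and uniform.

In that case $(x_e^t)$ is a bounded martingale, so $\Prob[x_e^\infty=\sigma_e]\le p_e(\sigma_e)$. Each move multiplies $d(x_e^t)$ by at most $1+V$, where $V$ is uniform on $[-1,1]$, and $\E\sqrt{1+V}<0.943$. By Markov's inequality, $e$ first freezes at time $t$ with probability at most $(0.943)^t/\sqrt{r_t}\le(0.97)^t\eps/100$. These probabilities sum to less than $\eps$.
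\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We prove the following more general statement. Without the spread requirement it is the decomposition theorem of Baum and Trotter \cite{BT}.

\begin{thm}\label{thm:TU}
Let $(b_e)_{e\in E}$ be the columns of a totally unimodular matrix, and suppose that $b(E)=k\beta$ for a positive integer $k$ and an integer vector $\beta$. Let $A\subseteq E$ and $\rho\ge1/k$, and suppose that all leverages in $A$ are at most $\rho$. Then there is a random map $\phi:E\to[k]$ such that always $b(\phi^{-1}(i))=\beta$ for every $i$, and $\phi|_A$ is $O(\rho)$-spread.
\end{thm}

We call the elements of $E$ edges.

\subsection{Outline}

\begin{enumerate}
\item We group the colors into $N=\Theta(1/\rho)$ blocks, which form the leaves of a binary tree. It suffices to send the edges to the leaves in a spread way, with exactly the right sum at each leaf.
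\item Corollary \ref{cor:partition} gives each internal node a small \emph{reservoir} of edges whose quadratic form approximates a multiple of $Q(A)$. All reservoirs are chosen at the start.
\item The reservoirs do not have the right sums. We cancel their error by biasing the probabilities with which the other edges go to each leaf (Claim \ref{clm:plan}).
\item We push the edges down the tree using Theorem \ref{thm:komlos}. At each node we keep the error small as measured by the electrical flows in its reservoir and in all reservoirs below it (Claim \ref{clm:error}). The node's own reservoir then removes the error exactly.
\item At height $h$ an edge loses a factor $1+O(h^{-2})$ in spread. It serves in at most one reservoir, so its total loss is bounded (Claim \ref{clm:spread}).
\end{enumerate}

\subsection{The proof}

Total unimodularity enters only through the following observation.

\begin{observation}\label{obs:TU}
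Let $P,P'\subseteq E$.
\begin{enumerate}
\item If $x\in[0,1]^P$ and $\sum_{e\in P}x_eb_e$ is integral, then it equals $b(J)$ for some $J\subseteq P$.
\item If $Q(P')\preceq\gamma Q(P)$, then $Z(P')\subseteq\gamma Z(P)$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) is the Hoffman--Kruskal theorem \cite[Chapter 19]{Sch}. For (b), comparing support functions, we need $\sum_{e\in P'}|z_e|\le\gamma\sum_{e\in P}|z_e|$ for each vector $z$ in the row space of the matrix. If $z$ has entries in $\{0,\pm1\}$, then $|z_e|=z_e^2$, and this is the hypothesis. By total unimodularity, every $z$ in the row space is a nonnegative combination of such vectors whose nonzero entries agree in sign with $z$. (For graphs, this is the decomposition of a function into its level sets.) The inequality follows by linearity.
\end{proof}

Let $c>0$ be a sufficiently small absolute constant. By Observation \ref{obs:TU}(a), any set of edges with sum $j\beta$ splits into $j$ sets with sum $\beta$: round the constant vector $1/j$ and repeat. In particular, we may assume that $\rho\le c/2$.

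Let $N$ be the largest power of two with $N\rho\le c$. Then $2\le N\le k$. Divide $[k]$ into $N$ blocks, with sizes $k_\ell$ differing by at most one, and put $\alpha_\ell=k_\ell/k\in[1/(2N),2/N]$. It suffices to find a random map $E\to[N]$ whose $\ell$th class always has sum $k_\ell\beta$, and whose restriction to $A$ is $O(1/N)$-spread. Indeed, we can then split each class among the colors of its block, and the color of an edge determines its class.

Take a complete binary tree with leaf set $[N]$. We identify a node with the set of leaves below it, so a node of height $h$ has size $2^h$. Write $\alpha(\nu)=\sum_{\ell\in\nu}\alpha_\ell$. An internal node $\nu$ has children $\nu'$ and $\nu''$, and we put
\[
\theta_\nu=\alpha(\nu')/\alpha(\nu)\in[1/5,4/5].
\]

\subsubsection*{Reservoirs}
Apply Corollary \ref{cor:partition} to $A$ with $M=2^8N$. In advance, allot $\lceil2^{h/2}\rceil$ labels from $[M]$ to each internal node $\nu$ of height $h$, with different nodes receiving disjoint sets. This uses at most $2N\sum_{h\ge1}2^{-h/2}<5N$ labels. The \textbf{reservoir} $R_\nu$ is the union of the classes allotted to $\nu$. Put $R=\bigcup_\nu R_\nu$ and $B=A\setminus R$. Then
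\begin{equation}\label{eq:res}
\frac{2^{h/2}}{2M}Q(A)\preceq Q(R_\nu)\preceq\frac{4\cdot2^{h/2}}MQ(A),\qquad Q(R)\preceq\frac{10N}MQ(A),\qquad Q(B)\succeq\frac12Q(A).
\end{equation}
For $g$ in the span of $(b_e)_{e\in A}$, define $T_\nu g=(b_e^TQ(R_\nu)^+g)_{e\in R_\nu}$. In a graph this is the electrical flow in $R_\nu$ with demand $g$. We have
\begin{equation}\label{eq:T}
\sum_{e\in R_\nu}(T_\nu g)_eb_e=g,\qquad\|T_\nu b_f\|_2^2=b_f^TQ(R_\nu)^+b_f=O(c\,2^{-h/2})\quad(f\in A).
\end{equation}

\subsubsection*{Plans}
At each moment, every edge $e$ sits at a node and has a \textbf{plan} $\pi_e$, which is a probability measure on the leaves of that node. A plan at $\nu$ is \textbf{neutral} if $\pi_e(\ell)=\alpha_\ell/\alpha(\nu)$ for all $\ell\in\nu$. Initially the edges of $R_\nu$ sit at $\nu$, and all other edges sit at the root. Edges outside $B$ start with neutral plans.

\begin{claim}\label{clm:plan}
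The edges of $B$ can be given plans with $\alpha_\ell/2\le\pi_e(\ell)\le3\alpha_\ell/2$ such that $\sum_{e\in E}\pi_e(\ell)b_e=\alpha_\ell b(E)$ for every leaf $\ell$.
\end{claim}

\begin{proof}
Let
\[
w_\ell=\sum_{e\in R}\Big(\frac{\pi_e(\ell)}{\alpha_\ell}-1\Big)b_e=\sum_{\nu\ni\ell}\frac{b(R_\nu)}{\alpha(\nu)}-b(R),
\]
where the last sum is over internal nodes. By \eqref{eq:res} and Observation \ref{obs:TU}(b), $w_\ell\in\gamma Z(B)$ with
\[
\gamma=\sum_{h\ge1}\frac{2N}{2^h}\cdot\frac{8\cdot2^{h/2}}M+\frac{20N}M<\frac14.
\]
So $\sum_{e\in B}t_{e\ell}b_e=-w_\ell$ for some $t_{e\ell}\in[-1/4,1/4]$. Put $\bar t_e=\sum_\ell\alpha_\ell t_{e\ell}$. Since $\sum_\ell\alpha_\ell w_\ell=0$, we have $\sum_{e\in B}\bar t_eb_e=0$. The plans $\pi_e(\ell)=\alpha_\ell(1+t_{e\ell}-\bar t_e)$ are as required.
\end{proof}

When an edge moves from a node to one of its children, its plan is conditioned on that child. Hence any two nonzero values of a plan always differ by a factor of at most $12$.

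For an internal node $\mu$, define its \textbf{imbalance} by
\[
g_\mu=\sum_{e\in E}\big(\pi_e(\mu')-\theta_\mu\pi_e(\mu)\big)b_e.
\]
By Claim \ref{clm:plan}, all imbalances are initially zero. An edge with a neutral plan that sits at $\mu$, or at an ancestor of $\mu$, contributes nothing to $g_\mu$.

\subsubsection*{Moving the edges}
We process the internal nodes in order of decreasing height. We maintain that, when a node $\nu$ is reached,
\begin{equation}\label{eq:exact}
\sum_{e\in E}\pi_e(\nu)b_e=\alpha(\nu)b(E).
\end{equation}
This holds at the root. A node $\nu$ of height $h$ is processed in two steps.

\emph{The random step.} Let $D$ be the set of edges of $A\setminus R_\nu$ sitting at $\nu$. For $e\in D$ put $p_e=\pi_e(\nu')\in[1/13,12/13]$ and $\delta_e=\pi_e(\cdot\mid\nu')-\pi_e(\cdot\mid\nu'')$. We will choose $y\in\{0,1\}^D$, and move $e$ to $\nu'$ if $y_e=1$ and to $\nu''$ otherwise. This changes $\pi_e$ by $(y_e-p_e)\delta_e$.

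Only imbalances of nodes $\mu\subseteq\nu$ are affected. The vector $(T_\mu g_\mu)_{\mu\subseteq\nu}$ changes by $\sum_{e\in D}(y_e-p_e)a_e$, where
\[
a_e=\Big(\big(\delta_e(\mu')-\theta_\mu\delta_e(\mu)\big)T_\mu b_e\Big)_{\mu\subseteq\nu}.
\]
There are $2^{h-j}$ such nodes of height $j$, and for each of them the scalar coefficient is $O(2^{j-h})$. By \eqref{eq:T},
\begin{equation}\label{eq:column}
\|a_e\|_2^2=\sum_{j=1}^h2^{h-j}\cdot O(2^{2(j-h)})\cdot O(c\,2^{-j/2})=O(c\,2^{-h/2}).
\end{equation}
We choose $y$ by applying Theorem \ref{thm:komlos}, with $\eps=h^{-2}$, to the rescaled vectors $a_e$.

\emph{The exact step.} The edges still at $\nu$ are those of $R_\nu$ and some edges outside $A$. They all have neutral plans, and these stay neutral when the edges move to a child. So moving them does not change $g_\mu$ for any $\mu\subsetneq\nu$.

\begin{claim}\label{clm:error}
At the start of the exact step at $\nu$, the vector $g_\nu$ lies in the span of $(b_e)_{e\in A}$, and $\|T_\nu g_\nu\|_\infty\le1/5$.
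\end{claim}

\begin{proof}
The vector $g_\nu$ started at zero. It has changed only in the random steps at $\nu$ and its ancestors, and these move only edges of $A$. There is at most one such step at each height. By \eqref{eq:column} and Theorem \ref{thm:komlos},
\[
\|T_\nu g_\nu\|_\infty\le\sum_{j\ge1}O(\sqrt c\,2^{-j/4}j^6)=O(\sqrt c),
\]
which is at most $1/5$ for small $c$.
\end{proof}

Set $x_e=\theta_\nu-(T_\nu g_\nu)_e$ for $e\in R_\nu$, and $x_e=\theta_\nu$ for the other edges at $\nu$. All these values lie in $[0,1]$. Let $P$ be the set of edges sitting at $\nu'$ or below it. By \eqref{eq:T} and \eqref{eq:exact},
\[
b(P)+\sum_{e\text{ at }\nu}x_eb_e=\sum_{e\in E}\pi_e(\nu')b_e-g_\nu=\theta_\nu\alpha(\nu)b(E)=\alpha(\nu')b(E).
\]
The right side equals $\sum_{\ell\in\nu'}k_\ell\beta$, so it is integral. By Observation \ref{obs:TU}(a), some set $J$ of edges at $\nu$ has $b(J)=\sum x_eb_e$. Move $J$ to $\nu'$ and the remaining edges at $\nu$ to $\nu''$. Now \eqref{eq:exact} holds for $\nu'$, and hence for $\nu''$.

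When all nodes have been processed, each edge $e$ sits at a leaf $\ell(e)$. By \eqref{eq:exact}, the edges at leaf $\ell$ have sum $k_\ell\beta$. The next claim completes the proof of Theorem \ref{thm:TU}.

\begin{claim}\label{clm:spread}
The map $e\mapsto\ell(e)$, restricted to $A$, is $O(1/N)$-spread.
\end{claim}

\begin{proof}
Fix $S\subseteq A$ and $\sigma:S\to[N]$, and first condition on the reservoirs. Consider a random step at height $h$, given a past in which every edge of $S$ has moved towards its leaf $\sigma_e$. For $e\in S\cap D$, let $q_e\ge1/13$ be the mass that $\pi_e$ gives to the child containing $\sigma_e$. This number is determined by the reservoirs and $\sigma$. By Theorem \ref{thm:komlos}, all these edges move correctly with probability at most
\[
\prod_{e\in S\cap D}\exp(h^{-2})(q_e+h^{-2})\le\prod_{e\in S\cap D}\exp(14h^{-2})\,q_e.
\]
Multiply these bounds over all random steps, and bound the probabilities in exact steps by $1$. For each edge the factors $q_e$ telescope, and $\sum_hh^{-2}$ converges. An edge of $B$ takes only random steps, so it contributes $O(1/N)$. An edge of $R_\nu$ takes one exact step and then only random steps. It contributes $O(1/|\nu|)$ if $\sigma_e\in\nu$, and $0$ otherwise.

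So the conditional probability is at most $\prod_{e\in S}O(w_e)$, where
\[
w_e=\frac1N+\sum_{\nu\ni\sigma_e}\frac{\one[e\in R_\nu]}{|\nu|}.
\]
Each $w_e$ is a function of the label of $e$ in $[M]$. Its sum over all labels is at most $M/N+\sum_h2^{-h}\lceil2^{h/2}\rceil=O(1)$. The labeling is $(2/M)$-spread, so $\E\prod_{e\in S}w_e\le O(1/M)^{|S|}$.
\end{proof}

\subsection{Deducing the threshold results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every edge of $G$ has resistance at least $1/k$, so $\rho\ge1/k$. Theorem \ref{thm:TU}, with $A=E(G)$ and $\beta=\one_X-\one_Y$, gives an $O(\rho)$-spread 1-factorization $\phi$. The set $\{(e,i):e\in G_i\}$ is a $p$-random subset of $E(G)\times[k]$. Apply Theorem \ref{thm:FKNP}, with $\ell=n^2$, to the random set $\{(e,\phi(e)):e\in E(G)\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The upper bounds follow from Theorem \ref{thm:main} and Lemma \ref{lem:resist}. If $p\le\log n/(10k)$, then each edge independently lies in no $G_i$ with probability at least $n^{-1/5}$. So a.a.s.\ some edge lies in none of them.
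\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $H$ from Lemma \ref{lem:core}, and let $F=E(G)\setminus E(H)$. Apply Theorem \ref{thm:TU} with $E=E(G)$, $A=E(H)$ and $\rho=42/k$. Then apply Theorem \ref{thm:FKNP} to $\{(e,\phi(e)):e\in A\}$. The edges of $F$ are available in every color.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:limits}}\label{app}

Both lower bounds come from one identity. If $U\subseteq V(G)$ and $M$ is a perfect matching, then
\begin{equation}\label{eq:cut}
|M\cap E(U\cap X,Y\setminus U)|-|M\cap E(U\cap Y,X\setminus U)|=|U\cap X|-|U\cap Y|.
\end{equation}

\begin{proof}[Proof of the lower bound in (a)]
If $\kappa=k$, a fixed edge lies in some $G_i$ with probability at most $kp=o(1)$. Otherwise let $U$ define a cut with $\kappa<k$ edges. Summing \eqref{eq:cut} over a 1-factorization shows that $|U\cap X|=|U\cap Y|$. Hence, in every 1-factorization, a fixed edge of the cut shares its color with another edge of the cut. The lists allow this with probability at most $k\kappa p^2=o(1)$.
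\end{proof}

\begin{proof}[Proof of (b)]
We close the ``series of resistors'' of \cite{GKK,GLS} into a ring. Take $k$ copies of $K_{k,k}$, with parts $X_i,Y_i$ indexed by $i\in\mathbb Z_k$. Delete a matching of size $r$ from each. Join the deficient vertices of $Y_i$ to those of $X_{i+1}$ by a matching, which we call a bundle.

Any two vertices of one copy are joined inside it by $\Omega(k)$ edge-disjoint paths of length at most three, so the resistance between them is $O(1/k)$. For an edge of a bundle, average $r$ unit flows, one through each edge of that bundle. This shows that its resistance is $O(1/k)+1/r=O(1/r)$.

By \eqref{eq:cut}, a perfect matching uses equally many edges from all bundles. So if $G_1,\dots,G_k$ factorize $G$, then some $G_i$ meets every bundle. For $p\le\log k/(10r)$ we have $(1-p)^r\ge k^{-1/5}$. The probability of this event is therefore at most $k(1-k^{-1/5})^k=o(1)$.
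\end{proof}

For the upper bound in (a) we stop splitting at connectivity $\Theta(\log n)$, where union bounds still work. We use Karger's bound \cite{Ka}: a $\lambda$-edge-connected graph on $2n$ vertices has at most $n^{O(t)}$ cuts with at most $t\lambda$ edges, for $t\ge1$.

\begin{claim}\label{clm:halve}
Let $K$ be a large absolute constant. Let $H\subseteq G$ be spanning, $d$-regular and $\lambda$-edge-connected, and suppose that $\eps=K\sqrt{\log n/\lambda}\le1/10$. Then $H$ has a $(1/2+3\eps)$-spread random partition into two regular graphs, each of which is always $(1/2-3\eps)\lambda$-edge-connected.
\end{claim}

\begin{proof}
Let $\theta=\lfloor d/2\rfloor/d$, so that $|\theta-1/2|\le\eps/2$. Independently put each edge in a set $R$ with probability $\eps$, and set $x_e=\theta$ for $e\in R$. For the other edges, let $x_e\in\{0,1\}$ be independent with mean $\theta$.

Consider a cut $U$ with $s$ edges. Take the numbers of its edges of each of the three types, and the sum $\sum_e(x_e-\theta)\langle b_e,\one_U\rangle$. By Hoeffding's inequality, all four are within $\eps s/6$ of their means, except with probability $\exp(-\Omega(\eps^2s))=n^{-\Omega(K^2s/\lambda)}$. By Karger's bound, this holds for all cuts with probability at least $1-1/n$. Condition on that event.

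Every cut with $s$ edges now contains at least $\eps s/2$ edges of $R$. By the max-flow min-cut theorem, $\sum_e(x_e-\theta)b_e\in\frac13Z(R)$. So we can change $x$ on $R$, staying in $[0,1]$, to make $\sum_ex_eb_e=\theta\,b(E(H))$. Rounding on $R$ by Observation \ref{obs:TU}(a) gives two regular graphs, and the edges outside $R$ already provide the required connectivity.

Before conditioning, each edge is independently in $R$ or on a prescribed side with probability at most $1/2+3\eps/2$. The conditioning costs a factor of at most $(1-1/n)^{-1}\le1+\eps$. This gives the spread bound.
\end{proof}

\begin{proof}[Proof of the upper bound in (a)]
Let $K'$ be a constant much larger than $K^2$. We may assume $\kappa\ge K'\log n$, since otherwise $p=1$. Let $2^J$ be the largest power of two not exceeding $\kappa/(K'\log n)$. Apply Claim \ref{clm:halve} recursively to depth $J$, with
\[
\lambda_0=\kappa,\qquad\eps_j=K\sqrt{\log n/\lambda_j},\qquad\lambda_{j+1}=(1/2-3\eps_j)\lambda_j.
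\]
By induction $\lambda_j\ge2^{-j-1}\kappa$, and $\sum_{j<J}\eps_j=O(K/\sqrt{K'})$. We obtain an $O(2^{-J})$-spread partition of $G$ into regular graphs. Factorizing each of them by K\"onig's theorem gives an $O(\log n/\kappa)$-spread 1-factorization. Theorem \ref{thm:FKNP} completes the proof.
\end{proof}

\end{document}
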